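\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Fact}[Thm]{Fact}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\title{$\aleph_0$-categorical groups and tree properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

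\begin{abstract}
We prove that every $\aleph_0$-categorical group with a simple theory is finite-by-abelian-by-finite. More generally, an $\aleph_0$-categorical group which is not of this form has TP$_2$ or the strict order property, and the analogous statement holds for rings. No rank is assumed to exist. These results come from a theorem about arbitrary $\aleph_0$-categorical structures: for every definable bilinear map on two infinite abelian groups, some nonzero element has infinite annihilator.
\end{abstract}

\maketitle

\section{Introduction}

Mekler's construction \cite{Mekler} stores a graph in the commutator map of a nilpotent group of class 2. The group is stable, simple, NIP or NTP$_2$ exactly when the graph is \cite{Mekler, Baudisch, CH}. Ahn \cite{Ahn} added NTP$_1$ and NSOP$_1$ to this list, and a general transfer principle is given in \cite{BPT}. So these properties by themselves place few restrictions on a commutator map. As Ahn points out, one property that gets lost is $\aleph_0$-categoricity. This raises the question whether an $\aleph_0$-categorical group without the tree property can have a nontrivial commutator map at all, apart from finite pieces.

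The question is older than Mekler's construction. Felgner \cite{Felgner} and Baur, Cherlin and Macintyre \cite{BCM} showed that $\aleph_0$-categorical stable groups are nilpotent-by-finite. In the $\omega$-stable case they are abelian-by-finite \cite{BCM}, and the Baur--Cherlin--Macintyre conjecture asserts this for all stable ones. There is a parallel conjecture for rings; see \cite{Krupinski}. Macpherson \cite{Macpherson} extended the nilpotency theorem to theories without the strict order property (NSOP).

The published results that go from nilpotent to abelian all assume some rank. Evans and Wagner \cite{EW} proved that $\aleph_0$-categorical supersimple groups are finite-by-abelian-by-finite. Dobrowolski and Wagner \cite{DW} obtained this for finite burden, and Invitti \cite{Invitti} for finite-dimensional theories. These hypotheses do not cover all $\aleph_0$-categorical simple theories.

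We answer the question for all simple theories. The main theorem needs no assumption from classification theory.

\begin{Thm} \label{main}
Let $U\times V\to W$ be a bilinear map of abelian groups which is interpretable in an $\aleph_0$-categorical structure. If $U$ and $V$ are infinite, then some nonzero element of $U$ or of $V$ has infinite annihilator.
\end{Thm}

Its consequences for groups and rings are as follows.

\begin{Cor} \label{intro cor}
Let $T$ be an $\aleph_0$-categorical theory which is simple or, more generally, NTP$_2$ and NSOP.
\begin{enumerate}
\item Every group interpretable in $T$ has a definable normal subgroup of finite index whose derived subgroup is finite.
\item Every associative ring interpretable in $T$ has a definable ideal $I$ of finite index such that $I^2$ is finite.
\end{enumerate}
\end{Cor}

The two conjectures on stable structures are special cases. The finite derived subgroup in (1) cannot be avoided, as infinite extraspecial groups show. Simplicity cannot be weakened to NSOP$_1$, because the generic group of class 2 and odd prime exponent is $\aleph_0$-categorical and NSOP$_1$ \cite{EMRS}. We do not know whether NTP$_2$ alone suffices.

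To prove Theorem \ref{main} we take a counterexample and code arbitrarily long tuples by tuples of a fixed length, contradicting the Ryll-Nardzewski theorem. Counting generators gives a real-valued dimension in any $\aleph_0$-categorical structure, and the bilinear map makes this dimension additive up to a constant factor. The central step shows that $O(\log(1/\delta))$ parameters, taken from any infinite subgroup of $U$, suffice to define a subgroup of $V$ of dimension about $\delta$. Iterating this gives an infinite sequence of parameters of finite total dimension. Every initial segment of the sequence can then be recovered from a fixed tuple and four elements of $W$.

The reduction of problems on groups and rings to bilinear maps follows \cite{EW, DW}. Coding an unbounded amount of information by a sum of products is in the spirit of Cherlin's work on nil rings \cite{Cherlin}, and our use of random matrices is a form of universal hashing \cite{CW}.

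Section 2 introduces the dimension, and Section 3 contains the linear algebra. In Section 4 we normalize a counterexample and prove the dimension inequalities. In Section 5 we construct the small subgroups, and in Section 6 we prove Theorem \ref{main}. Section 7 derives the results on tree properties.

\section{Counting generators}

Let $M$ be a countably infinite $\aleph_0$-categorical structure in a countable language, and let $T$ be its theory. We work in $M^{eq}$. Definable means definable over a finite set of parameters. The following consequences of the Ryll-Nardzewski theorem will be used freely.

\begin{Fact} \label{RN}
Let $B$ be finite.
\begin{enumerate}[(1)]
\item The orbits of $\Aut(M/B)$ on a sort are the types over $B$, and there are finitely many. A subset of a sort is $B$-definable if and only if it is $\Aut(M/B)$-invariant.
\item Let $S,S'$ be sorts. The size of $S\cap\acl(Bz)$ and the number of $Bz$-definable subsets of $S$ are bounded as $z$ ranges over $S'$.
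\item The members of a definable family of sets lie in finitely many $\Aut(M)$-orbits. In particular the finite members have bounded size.
\item A definable group is locally finite and has finite exponent. The subgroup generated by a definable subset is definable and is generated in boundedly many steps.
\end{enumerate}
\end{Fact}

\begin{Def}
For definable sets $X,Y$ we write $X\preceq Y$ if there is a finite $B$ such that every $x\in X$ lies in $\acl(By)$ for some $y\in Y$.
\end{Def}

This relation is transitive and is compatible with Cartesian products.

\begin{Lemma} \label{no compression}
If $X$ is infinite and $X^m\preceq X^n$, then $m\leq n$.
\end{Lemma}
\begin{proof}
Otherwise $X^{n+1}\preceq X^n$, say over $B$. Applying this repeatedly to $n+1$ entries, we see that every finite tuple from $X$ is algebraic over $B$ and an $n$-tuple from $X$. This contradicts Fact \ref{RN}(2).
\end{proof}

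\begin{Def}
For a definable set $X$, let $g_n(X)$ be the least $m$ such that every element of $X^n$ is algebraic over some element of $M^m$. This sequence is subadditive, so we may define the \emph{dimension} of $X$ by
\[ d(X)=\lim_{n\to\infty} g_n(X)/n. \]
\end{Def}

\begin{Rem}
The dimension is invariant under $\Aut(M)$ and vanishes on finite sets. If $X\preceq Y$, then $g_n(X)\leq g_n(Y)+O(1)$, so $d(X)\leq d(Y)$. We have $d(X\times Y)\leq d(X)+d(Y)$ and $d(X^k)=k\,d(X)$. Lemma \ref{no compression} gives $d(M)=1$.
\end{Rem}

The next lemma takes the place of generic types.

\begin{Lemma} \label{avoid}
Let $Y,Z$ be nonempty definable sets. For $1\leq j\leq k$ let $(R_{e,j})_e$ be a definable family of subsets of $Y^k$. Call $D\subseteq Y$ a \emph{section} if it is obtained from some $R_{e,j}$ by fixing all coordinates except the $j$-th. Suppose that $d(D\times Z)<d(Y\times Z)$ for every section $D$. Then there is a finite $\Omega\subseteq Y^k$ such that, for every $e$, some point of $\Omega$ lies outside $R_{e,1}\cup\dots\cup R_{e,k}$.
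\end{Lemma}
\begin{proof}
By Fact \ref{RN}(3) there are $\alpha<d(Y\times Z)$ and $b\geq0$ such that $g_n(D\times Z)\leq\alpha n+b$ for all $n$ and all sections $D$.

Suppose that for every nonempty finite $E\subseteq Y$ there is a section $D$ with $|E\cap D|\geq|E|/k$. Removing such subsets one after another, we cover any $n$ points of $Y$ by $O(\log n)$ sections. So any $n$-tuple from $Y\times Z$ splits into $O(\log n)$ subtuples, each taken from one set $D\times Z$. Hence $g_n(Y\times Z)\leq\alpha n+O(\log n)$, a contradiction.

Thus some nonempty finite $E\subseteq Y$ satisfies $|E\cap D|<|E|/k$ for all sections $D$. Let $\Omega=E^k$. Each $R_{e,j}$ contains fewer than $|\Omega|/k$ points of $\Omega$.
\end{proof}

\section{Spaces of linear maps}

Fix a prime $p$, and let $\kk$ be an algebraic closure of $\Fp$. Let $A$ be a set of linear maps $P\to Q$ between finite-dimensional spaces. For $P'\leq P$ we write $AP'=\sum_{a\in A}aP'$.

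\begin{Rem} \label{maximizer}
For $r\geq1$ the function $\theta(P')=r\dim P'-\dim AP'$ satisfies
\[ \theta(P'+P'')+\theta(P'\cap P'')\geq\theta(P')+\theta(P''). \]
So there is a unique largest subspace at which $\theta$ attains its maximum.
\end{Rem}

We need the following characterization of full noncommutative rank.

\begin{Fact} \cite{FR}, \cite[Section 1.2]{IQS} \label{ncrank}
Let $\cB$ be a space of linear maps $P\to Q$ between $\kk$-spaces of the same finite dimension. If $\dim\cB P'\geq\dim P'$ for all $P'\leq P$, then for some $l\geq1$ the space $\cB\otimes M_l(\kk)$ contains an invertible map $P^l\to Q^l$.
\end{Fact}

\begin{Lemma} \label{blow up}
Let $A$ be a space of linear maps $P\to Q$ between finite $\Fp$-spaces, and let $r\geq1$ be an integer. If $\dim AP'\geq r\dim P'$ for all $P'\leq P$, then for some $l\geq1$ there is an $l\times rl$ matrix over $A$ which is injective as a map $P^{rl}\to Q^l$.
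\end{Lemma}
\begin{proof}
Take a space $P_1$ of dimension $\dim Q-r\dim P$. Regard $\cB=A^r\oplus\Hom(P_1,Q)$ as a space of maps $P^r\oplus P_1\to Q$, and let $P''$ be a subspace of the domain. If $P''\not\subseteq P^r$, then $\cB P''=Q$. Otherwise $\cB P''=AP'$, where $P'$ is the sum of the coordinate projections of $P''$. In both cases $\dim\cB P''\geq\dim P''$.

This inequality persists over $\kk$, because the subspace in Remark \ref{maximizer} is Galois invariant and hence defined over $\Fp$. By Fact \ref{ncrank} there is an invertible map in $\cB\otimes M_{l'}(\mathbb F_{p^e})$ for some $l',e$. View it as an element of $\cB\otimes M_l(\Fp)$ with $l=l'e$, and restrict it to $P^{rl}$.
\end{proof}

The next lemma is a weak form, valid over small fields, of the argument of Flanders \cite{Flanders}.

\begin{Lemma} \label{flanders}
Let $A$ be an additive group of linear maps $P\to Q$ between finite-dimensional spaces over any field. For some $R\geq0$ there are $P'\leq P$ of codimension $R$ and $Q'\leq Q$ of dimension $R$ such that $AP'\subseteq Q'$, and some element of $A$ has rank at least $R/2$.
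\end{Lemma}
\begin{proof}
We use induction on $\dim P$. If $A=0$, take $R=0$. Otherwise let $a\in A$ have rank $\rho>0$. Apply the induction hypothesis to the induced maps $\ker a\to Q/aP$. We obtain $R_1$, subspaces $P'$ and $Q'/aP$, and an element $b\in A$ whose induced map has rank $t\geq R_1/2$. Put $R=R_1+\rho$.

In suitable bases, $a$ and $b$ have corresponding square submatrices
\[ \begin{pmatrix} I_\rho&0\\0&0\end{pmatrix},\qquad \begin{pmatrix} b_{11}&b_{12}\\ b_{21}&b_{22}\end{pmatrix}, \]
with $b_{22}$ invertible of size $t$. Let $S=b_{11}-b_{12}b_{22}^{-1}b_{21}$. Then $\rk b\geq t+\rk S$ and $\rk(a+b)\geq t+\rk(S+I_\rho)$. One of these is at least $t+\rho/2\geq R/2$.
\end{proof}

\begin{Def}
We call an $\Fp$-linear abelian category \emph{finitary} if its objects have finite length and its Hom sets are finite. For finite $B$, let $\cC_B$ be the category of $B$-definable $\Fp$-vector spaces and $B$-definable linear maps. It is finitary by Fact \ref{RN}(1).
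\end{Def}

If $Y$ is a simple object of a finitary category, then $F=\End(Y)$ is a finite field, by the theorems of Schur and Wedderburn. If $u_1,\dots,u_t\in\Hom(Y,V)$ are independent over $F$, then they define a monomorphism $Y^t\to V$. The length of the socle of $V$ is the sum of the numbers $\dim_{\End(Y)}\Hom(Y,V)$ over the isomorphism types of simple objects $Y$.

\begin{Prop} \label{dense}
Let $V,W$ be objects of a finitary category, and let $A$ be a finite $\Fp$-space with a linear map $A\to\Hom(V,W)$. Let $r\geq1$ be an integer. Suppose that no $l\times rl$ matrix over $A$, for any $l\geq1$, is a monomorphism $V^{rl}\to W^l$. Then there are a simple object $Y$, with $F=\End(Y)$, and a nonzero $F$-subspace $P\leq\Hom(Y,V)$ such that the subspace $AP\leq\Hom(Y,W)$ satisfies
\begin{enumerate}[(a)]
\item $\dim_F AP<r\dim_F P$, and
\item $AP=A_0P$ for some $A_0\leq A$ of dimension at most $\lceil 4r\ln(r\dim_F P)\rceil$.
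\end{enumerate}
\end{Prop}
\begin{proof}
Suppose that no pair $Y,P$ satisfies (a). Then $\dim AP'\geq r\dim P'$ holds for all $\Fp$-subspaces $P'$ of each $\Hom(Y,V)$, because the subspace in Remark \ref{maximizer} is invariant under $F^\times$. This inequality passes to a direct sum, as one sees by intersecting with one summand and projecting to the other. Apply Lemma \ref{blow up} to $\bigoplus_Y\Hom(Y,V)$, where $Y$ runs over the types of simple subobjects of $V$. We get a matrix $V^{rl}\to W^l$ whose kernel has no simple subobject, contrary to the hypothesis.

So we can choose $Y$, and then a nonzero $P$ for which $\mu=\dim_F AP/\dim_F P$ is least, with $\mu<r$. Put $Q=AP$, and let $Q_0\leq Q$ have codimension $c$. Apply Lemma \ref{flanders} to the induced maps $P\to Q/Q_0$. By the minimality of $\mu$,
\[ \dim Q-\mu R=\mu\dim P'\leq\dim AP'\leq\dim Q-c+R. \]
Hence $c\leq(\mu+1)R\leq2rR$. So for some $a\in A$ the subspace $Q_0+aP$ has codimension at most $(1-1/(4r))c$. Starting from $Q_0=0$, we reach $Q$ within the number of steps given in (b).
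\end{proof}

\section{Nonsingular maps}

Given a bilinear map $U\times V\to W$, we denote its value at $(a,x)$ by both $ax$ and $xa$. For subgroups $U'\leq U$ and $V'\leq V$, we let $U'V'$ be the subgroup generated by their products. We put $\Ann(a)=\{x\in V\mid ax=0\}$, and define $\Ann(x)\leq U$ likewise.

\begin{Def}
A definable bilinear map $U\times V\to W$ is \emph{almost nonsingular} if $U$ and $V$ are infinite and each of their nonzero elements has finite annihilator.
\end{Def}

Theorem \ref{main} says that there is no such map. Until the end of Section 6 we suppose that there is one.

Its restriction to infinite definable subgroups is again almost nonsingular. As $U$ has finite exponent, its $p$-torsion subgroup is infinite for some prime $p$, so we may assume $pU=0$. Then $pV$ annihilates $U$, so $pV=0$. Taking $W=UV$, we may assume that all three groups are $\Fp$-spaces. By Fact \ref{RN}(4), $W\preceq(U\times V)^N$ for some $N$.

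Our first aim is to make $U$ and $V$ comparable in size.

\begin{Lemma} \label{internal subgroup}
Let the map be defined over $B$. Suppose that, for some $r$, no $l\times rl$ matrix over $U$ is injective as a map $V^{rl}\to W^l$. Then for some $x\in V$ the group $V_x=V\cap\dcl(BxU)$ is infinite. It is $Bx$-definable, and $V_x\preceq U^k$ for some $k$.
\end{Lemma}
\begin{proof}
The relation $v\in V_x$ is invariant over $B$, so the $V_x$ form a $B$-definable family. Since $V_x$ consists of finitely many orbits over $Bx$, we have $V_x\preceq U^k$ for some $k$.

Let $A\leq U$ be finite, and take $Y,P$ from Proposition \ref{dense} in $\cC_{BA}$. The nonzero members of $P$ are injective. Choose nonzero $f_0\in P$ and $y\in Y$, and put $x=f_0(y)$. Then $y\in\dcl(BAx)$, so $f\mapsto f(y)$ embeds $P$ in $V_x$. Therefore
\[ |V_x|^r\geq|P|^r>|AP|\geq|Ax|\geq|A|/|\Ann(x)|. \]
The annihilators of nonzero elements have bounded size, and $A$ can be arbitrarily large. By Fact \ref{RN}(3) some $V_x$ is infinite.
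\end{proof}

\begin{Prop} \label{balanced}
After restricting to infinite definable subgroups, we may assume that $U\preceq V^k$ and $V\preceq U^k$ for some $k$.
\end{Prop}
\begin{proof}
Take $r=3N$. If there were definable injections $V^{rl}\to W^l$ and $U^{rl'}\to W^{l'}$, then
\[ (U\times V)^{3Nll'}\preceq W^{2ll'}\preceq(U\times V)^{2Nll'}, \]
contrary to Lemma \ref{no compression}. So Lemma \ref{internal subgroup} applies, possibly with $U$ and $V$ exchanged. Replacing $V$ by $V_x$, we may assume $V\preceq U^k$. Let everything be defined over $B$.

Put $S_0=U$ and $S_1=V$. Suppose $S_i,S_{i+1}$ are infinite subgroups on opposite sides, defined over $Bx_0\dots x_{i-1}$, with $S_{i+1}\preceq S_i^k$ for some $k$. Then $W_i=S_iS_{i+1}$ satisfies $W_i\preceq S_i^{k'}$ for some $k'$. By Lemma \ref{no compression} there is no definable injection $S_i^{(k'+1)l}\to W_i^l$. So Lemma \ref{internal subgroup} gives $x_i\in S_i$ and an infinite $Bx_0\dots x_i$-definable subgroup $S_{i+2}\leq S_i$ with $S_{i+2}\preceq S_{i+1}^{k''}$ for some $k''$. This continues the construction. Note that $W_0\supseteq W_1\supseteq\cdots$.

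If $S_i\preceq S_{i+1}^k$ for some $i$ and $k$, we are done. Suppose not, and let
\[ D_i=\{c\in S_i\mid cy\in W_{i+1}\text{ for some nonzero }y\in S_{i+1}\}. \]
Here $c$ is algebraic over $B$, $y$ and $cy$, so $D_i\preceq S_{i+1}\times W_{i+1}\preceq S_{i+1}^k$ for some $k$. Hence we can choose $c_i\in S_i\setminus D_i$. As $S_{i+2}\subseteq D_i$, the elements $c_0,c_2,c_4,\dots$ are distinct.

For $L\geq1$ put
\[ h=\Bigl(\sum_{i<L}c_ic_{i+1},\ \sum_{i<L}c_ix_{i+1}\Bigr)\in W^2. \]
We claim that $c_i,x_i\in\dcl(Bc_0x_0h)$ for all $i\leq L$. Suppose this holds up to some $i<L$. Then $S_{i+1}$ and $W_{i+1}$ are definable over $Bc_0x_0h$. Subtracting the first $i$ terms from each sum, we find $c_ic_{i+1}$ and $c_ix_{i+1}$ modulo $W_{i+1}$. Since $c_i\notin D_i$, this determines $c_{i+1}$ and $x_{i+1}$. The claim follows, and for large $L$ it contradicts Fact \ref{RN}(2).
\end{proof}

Take a map as in Proposition \ref{balanced}, with $W=UV$. Name its parameters, together with those witnessing the two relations $\preceq$. Then replace $M$ by the structure induced on $U\times V$. This structure is $\aleph_0$-categorical, the map is $\emptyset$-definable in $M^{eq}$, and both relations still hold. Now $M\preceq U^{k+1}$ and $M\preceq V^{k+1}$, so $d(U)$ and $d(V)$ lie in $(0,1]$. Put
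\[ \sigma=\min\{d(U),d(V)\},\qquad C=2d(W)/\sigma. \]
We have $C\geq2$ since $V\preceq W$. The setting is symmetric, so all results below also hold with $U$ and $V$ exchanged.

\begin{Lemma} \label{hash}
Let $(X_e)_e$ be a definable family of subsets of $V^k$, and let $m\geq1$. Suppose that some nonempty definable $Z$ satisfies $d(X_e\times Z)<d(U^m\times Z)$ for all $e$. Then there is a finite set $\Omega$ of $m\times k$ matrices over $U$ such that, for every $e$, some member of $\Omega$ kills no nonzero element of $X_e$.
\end{Lemma}
\begin{proof}
Regard a matrix as a $k$-tuple of columns from $U^m$. Let $R_{e,j}$ be the set of matrices which kill some $x\in X_e$ with $x_j\neq0$. As $\Ann(x_j)$ is finite, the $j$-th column of such a matrix is algebraic over $x$ and the other columns. So each section $D$ of $R_{e,j}$ satisfies $D\preceq X_e$, and Lemma \ref{avoid} applies.
\end{proof}

\begin{Lemma} \label{fibres}
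Let $X$ and $Z\subseteq X\times V^k$ be definable. If every fibre $Z_b$, for $b\in X$, has dimension at most $\varepsilon$, then $d(Z)\leq d(X)+C\varepsilon$.
\end{Lemma}
\begin{proof}
Fix $n$ and put $m=\lfloor2n\varepsilon/\sigma\rfloor+1$. For $\bar b\in X^n$ let $Z_{\bar b}=Z_{b_1}\times\dots\times Z_{b_n}$. The difference set $Z_{\bar b}-Z_{\bar b}$ has dimension at most $2n\varepsilon<d(U^m)$. By Lemma \ref{hash}, there are finitely many definable maps $V^{kn}\to W^m$ such that one of them is injective on any given $Z_{\bar b}$. Hence $Z^n\preceq X^n\times W^m$, and $n\,d(Z)\leq n\,d(X)+m\,d(W)$. Divide by $n$ and let $n\to\infty$.
\end{proof}

In particular, if $f$ is a definable homomorphism on a subgroup $H\leq V^k$, then
\begin{equation} \label{hom ineq}
d(H)\leq d(f(H))+C\,d(\ker f).
\end{equation}

\begin{Lemma} \label{products}
For definable subgroups $H_1,\dots,H_R$ of $V$,
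\[ d(H_1)+\dots+d(H_R)\leq C\,d(H_1\times\dots\times H_R). \]
\end{Lemma}
\begin{proof}
We may assume that every $d(H_j)$ is positive. Fix $n$, and let $m_j\geq0$ be the largest integer with $m_j\,d(W)<n\,d(H_j)$. There is no definable injection $H_j^n\to W^{m_j}$. So Lemma \ref{hash} gives
\[ d(U^{m_j}\times Z)\leq d(H_j^n\times Z) \]
for every nonempty definable $Z$; for $m_j=0$ this is trivial. Replacing the factors one at a time, we get $\sigma\sum_jm_j\leq n\,d(H_1\times\dots\times H_R)$. Since $m_j\geq n\,d(H_j)/d(W)-1$, the result follows as $n\to\infty$.
\end{proof}

\section{Small subgroups}

Put $\delta_0=\sigma/(2C)$, so that $\delta_0\leq1/4$. This section proves the following.

\begin{Prop} \label{small subgroups}
There is a constant $K$ with the following property. For every infinite subgroup $X\leq U$ and every $\delta$ with $0<\delta\leq\delta_0$, there is a subgroup $H\leq V$, definable over at most $K\ln(1/\delta)$ elements of $X$, such that
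\[ \delta\leq d(H)\leq2C^2\delta. \]
\end{Prop}

It is essential that $K$ does not depend on $X$. We use two combinatorial results.

\begin{Fact} \label{comb}
\begin{enumerate}[(1)]
\item \cite{GLR} If the $n$-dimensional subspaces of an infinite $\Fp$-space are colored with finitely many colors, then there are arbitrarily large finite subspaces whose $n$-dimensional subspaces all have the same color.
\item \cite{Erdos} Given $k$ and $\varepsilon>0$, if $E$ is a sufficiently large finite set, then every subset of $E^k$ of density at least $\varepsilon$ contains a product of $k$ two-element sets.
\end{enumerate}
\end{Fact}

Fix $X$ and $\delta$, and put
\[ \ell=1/\delta,\qquad r=\lfloor C\rfloor+1,\qquad s=\lfloor4\log_2\ell\rfloor+1,\qquad n=s+\lceil4r\ln(r\ell)\rceil. \]
Then $3n\leq K\ln(1/\delta)$ for a constant $K$ depending only on $C$. Call a subspace $B\leq X$ \emph{admissible} if $\dim B\leq3n$. For the rest of the section we assume, for a contradiction, that
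\begin{equation} \label{gap}
d(H)\notin[\delta,2C^2\delta]\quad\text{for all admissible $B$ and all $B$-definable $H\leq V$.}
\end{equation}

\begin{Def}
An object of $\cC_B$ is \emph{negligible} if each of its composition factors $Y$ has $d(Y)<\delta$. These objects form a Serre subcategory. We denote the quotient category by $\cD_B$.
\end{Def}

We use the standard properties of quotient categories \cite[Chapter III]{Gabriel}. The functor $\cC_B\to\cD_B$ is exact and kills exactly the negligible objects. Every subobject in $\cD_B$ comes from a subobject in $\cC_B$. Every morphism is represented by a map from a subobject to a quotient, so $\cD_B$ is finitary.

Each $a\in B$ gives a morphism $V\to W$ in $\cD_B$. It is a monomorphism if $a\neq0$, because finite groups are negligible.

\begin{Lemma} \label{quotient}
Let $B$ be admissible.
\begin{enumerate}[(1)]
\item A $B$-definable $H\leq V$ is negligible if and only if $d(H)<\delta$. A negligible subgroup of $V^k$ has dimension at most $k\delta$.
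\item In $\cD_B$ the socle of $V$ has length at most $\ell$.
\item In $\cD_B$ no $l\times rl$ matrix over $B$ is a monomorphism $V^{rl}\to W^l$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $d(H)<\delta$, then the same holds for all subquotients of $H$. For the converse we go up a composition series. If $d(H')<\delta$ and $d(H/H')<\delta$, then $d(H)\leq(1+C)\delta$ by \eqref{hom ineq}, and so $d(H)<\delta$ by \eqref{gap}. A negligible subgroup of $V^k$ lies in the product of its projections, which are negligible.

(2) Let $H_1,\dots,H_R\leq V$ represent independent simple subobjects. By (1) and \eqref{gap} we have $d(H_j)>2C^2\delta$. The sum map $H_1\times\dots\times H_R\to V$ has negligible kernel. By Lemma \ref{products} and \eqref{hom ineq},
\[ 2C^2\delta R\leq C\,d(H_1\times\dots\times H_R)\leq C(1+CR\delta). \]
Thus $R\leq1/(C\delta)\leq\ell$.

(3) If such a matrix has negligible kernel, then \eqref{hom ineq} gives
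\[ rl\sigma\leq l\,d(W)+Crl\delta\leq lC\sigma/2+rl\sigma/2. \]
So $r\leq C$, which is false.
\end{proof}

\begin{Rem} \label{functors}
Let $B,B'$ be admissible, and let $\gamma\in\Aut(M)$ satisfy $\gamma(B)\subseteq B'$. Applying $\gamma$ is an exact functor $\cC_B\to\cC_{B'}$ which preserves negligible objects. So it induces an exact functor $\gamma_*:\cD_B\to\cD_{B'}$, which depends only on the restriction of $\gamma$ to $B$. This functor fixes $V$ and $W$ and sends the morphism $a$ to $\gamma(a)$. By Lemma \ref{quotient}(1) it kills no nonzero subobject of $V$. When $\gamma$ is the identity we omit it from the notation.
\end{Rem}

Let $A\leq X$ have dimension $n$. By Lemma \ref{quotient} and Proposition \ref{dense}, there are a simple subobject $Y_A$ of $V$ in $\cD_A$, with $F_A=\End(Y_A)$, and a nonzero $F_A$-subspace $P_A\leq\Hom(Y_A,V)$ such that
\begin{equation} \label{spanning}
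\dim_{F_A}P_A\leq\ell,\qquad AP_A=A_0P_A\ \text{ for some $A_0\leq A$ of codimension $s$.}
\end{equation}
Choose these data with $|F_A|$ as small as possible. Then $|F_A|$ depends only on the $\Aut(M)$-orbit of $A$, so it takes finitely many values.

The plan is to move the $s$ basis vectors of $A$ outside $A_0$ in $2^s$ ways. We will show that the resulting copies of $P_A$ are independent, which makes the socle of $V$ too large. The difficulty is that $F_A$ may be very large and may act on these copies through different field embeddings. To control the embeddings we use a second subspace $A'$, which stays fixed.

\begin{Lemma} \label{configuration}
There are admissible subspaces $B=A\oplus A'$ and $B'$, with $\dim A=\dim A'=n$, such that the following hold.
\begin{enumerate}[(a)]
\item $|F_A|=|F_{A'}|$, and some simple object $Z$ of $\cD_B$ embeds in both $Y_A$ and $Y_{A'}$.
\item There are a basis $a_1,\dots,a_s$ of $A$ over $A_0$, elements $c_j^0\neq c_j^1$ of $B'$ for $1\leq j\leq s$, and automorphisms $\gamma_\eta$ for $\eta\in\{0,1\}^s$, such that $\gamma_\eta(B)\subseteq B'$, $\gamma_\eta(a_j)=c_j^{\eta(j)}$, and all the $\gamma_\eta$ agree on $A_0+A'$.
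\end{enumerate}
\end{Lemma}
\begin{proof}
Let $t$ be the number of types in $U^{2n}$. By Fact \ref{comb}(1), take a large finite subspace $E\leq X$ on whose $n$-dimensional subspaces $|F_A|$ is constant. Some type has density at least $1/t$ in $E^{2n}$. As $E$ is large, its realizations are linearly independent. Let $B\leq E$ be spanned by one of them. The group $\mathrm{GL}_{2n}(\Fp)$ permutes $E^{2n}$ by $\emptyset$-definable maps, so the type of every ordered basis of $B$ has density at least $1/t$.

Identifying $B$ with the plane over $\mathbb F_{p^n}$, we find $p^n+1>\ell$ pairwise complementary $n$-dimensional subspaces $A$ of $B$. Each $Y_A$ has a simple subobject in $\cD_B$. By Lemma \ref{quotient}(2) there are at most $\ell$ types of these. So two of the subspaces, $A$ and $A'$, satisfy (a).

Extend a basis of $A_0+A'$ to a basis of $B$ by $a_1,\dots,a_s\in A$. By Fact \ref{comb}(2), the realizations in $E^{2n}$ of the type of this basis include a product of two-element sets. Fix one choice in each of the first $2n-s$ factors, and let the remaining factors be $\{c_j^0,c_j^1\}$. Let $B'$ be the span of these $2n+s\leq3n$ elements. Fact \ref{RN}(1) provides the $\gamma_\eta$.
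\end{proof}

\begin{proof}[Proof of Proposition \ref{small subgroups}]
Take the configuration of Lemma \ref{configuration}. Each $\gamma_{\eta*}Z$ is nonzero and embeds in $V$. By Lemma \ref{quotient}(2), some simple object $Z^*$ of $\cD_{B'}$ embeds in $\gamma_{\eta*}Z$ for all $\eta$ in a set $\Theta_0$ of size at least $2^s/\ell$.

Fix embeddings into $\kk$ of the four fields $F_A$, $F_{A'}$, $\End(Z)$ and $\End(Z^*)$. The first two have the same image, say $\mathbb F_{p^e}$. Put
\[ \Psi=\Hom(Z^*,-)\otimes_{\End(Z^*)}\kk,\qquad \Psi_\eta=\Psi\circ\gamma_{\eta*}. \]
These are additive functors to $\kk$-spaces which preserve monomorphisms. We have $\dim\Psi V\leq\ell$, and $\Psi_\eta Z\neq0$ for $\eta\in\Theta_0$.

Suppose a finite subfield $F$ of $\kk$ acts on a $\kk$-space by $\kk$-linear maps. Call an integer $i$ an \emph{exponent} of the space if there is a nonzero vector on which each $\lambda\in F$ acts as the scalar $\lambda^{p^i}$. A nonzero space has an exponent. The number of exponents modulo $[F:\Fp]$ is at most the dimension of the space. We apply this to the action of $\End(Z)$ on $\Psi_\eta Z$, of $F_A$ on $\Psi_\eta Y_A$, and of $F_{A'}$ on $\Psi_\eta Y_{A'}$.

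\medskip
\noindent\emph{Claim 1.} There is an integer $i_A$ such that, for every $\eta$ and every exponent $i$ of $\Psi_\eta Z$, the number $i+i_A$ is an exponent of $\Psi_\eta Y_A$. There is likewise an integer $i_{A'}$ for $Y_{A'}$.

\smallskip
A basis of $\Hom(Z,Y_A)$ over $\End(Z)$ gives a monomorphism $u:Z^t\to Y_A$ in $\cD_B$, with $t\geq1$. For $\lambda\in F_A$ we have $\lambda\circ u=u\circ\Lambda(\lambda)$, where $\Lambda:F_A\to M_t(\End(Z))$ is a ring homomorphism. Choose a nonzero $v\in\kk^t$ and an integer $i_A$ with $\Lambda(\lambda)v=\lambda^{p^{i_A}}v$ for all $\lambda$. Let $z\in\Psi_\eta Z$ witness the exponent $i$. On the subspace $(\kk z)^t$ of $\Psi_\eta(Z^t)$, the matrix $\Lambda(\lambda)$ acts with its entries raised to the power $p^i$. So it multiplies the vector $(v_1^{p^i}z,\dots,v_t^{p^i}z)$ by $\lambda^{p^{i+i_A}}$. The image of this vector under the injective map $\Psi_\eta(u)$ proves the claim.

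\medskip
For $\eta\in\Theta_0$ choose an exponent $i_\eta$ of $\Psi_\eta Z$. The $\gamma_\eta$ agree on $A'$, so the space $\Psi_\eta Y_{A'}$ and its $F_{A'}$-action do not depend on $\eta$. This space has dimension at most $\ell$. By Claim 1 for $A'$, the $i_\eta$ take at most $\ell$ values modulo $e$. By Claim 1 for $A$, there are a set $\Theta\subseteq\Theta_0$ with $|\Theta|\geq2^s/\ell^2$ and a single integer $i$ which is an exponent of $\Psi_\eta Y_A$ for every $\eta\in\Theta$. Let $y_\eta\in\Psi_\eta Y_A$ witness this.

Write $P=P_A$ and $Q=AP$. For $\eta\in\Theta$ define additive maps $f_\eta:P\to\Psi V$ and $g_\eta:Q\to\Psi W$, both by the rule $x\mapsto\Psi_\eta(x)(y_\eta)$. Then
\begin{equation} \label{intertwine}
g_\eta(a\circ x)=\Psi(\gamma_\eta(a))\,f_\eta(x)\qquad(a\in A,\ x\in P).
\end{equation}
We have $f_\eta\neq0$, since the nonzero elements of $P$ are monomorphisms. Also $f_\eta(x\circ\lambda)=\lambda^{p^i}f_\eta(x)$ for $\lambda\in F_A$. The additive maps $P\to\Psi V$ with this last property form a $\kk$-space of dimension $\dim_{F_A}P\cdot\dim\Psi V\leq\ell^2$.

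\medskip
\noindent\emph{Claim 2.} The maps $f_\eta$, for $\eta\in\Theta$, are linearly independent over $\kk$.

\smallskip
We argue as in Dedekind's lemma on characters. Take a nontrivial relation $\sum\kappa_\eta f_\eta=0$ with the fewest terms. It has at least two terms, whose indices differ at some coordinate $j$. For $\epsilon=0,1$ let $f^\epsilon$ be the sum of the terms with $\eta(j)=\epsilon$, so that $f^0+f^1=0$.

The $\gamma_\eta$ agree on $A_0$. So \eqref{intertwine} shows that $\sum\kappa_\eta g_\eta$ vanishes on $A_0P$, which is all of $Q$ by \eqref{spanning}. Evaluating it at $a_j\circ x$ for $x\in P$, we obtain
\[ 0=\Psi(c_j^0)f^0+\Psi(c_j^1)f^1=\Psi(c_j^0-c_j^1)f^0. \]
As $c_j^0-c_j^1$ is a monomorphism, $f^0=0$. This is a shorter nontrivial relation, and the claim follows.

\medskip
Thus $2^s/\ell^2\leq|\Theta|\leq\ell^2$, contrary to the choice of $s$. Hence \eqref{gap} fails, and the proposition is proved.
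\end{proof}

\section{Coding}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the setting of Sections 4 and 5. Put
\[ n_i=2^in_0,\qquad \delta_{i+1}=\frac{\delta_i}{32C^3n_{i+1}}. \]
Then
\[ \ln(1/\delta_{i+1})\leq\ln(1/\delta_0)+(i+1)\ln(32C^3n_0)+(i+1)^2\leq2^i\bigl(\ln(32C^3n_0/\delta_0)+3\bigr). \]
So we can fix the integer $n_0$ large enough that $K\ln(1/\delta_{i+1})\leq n_i$ for all $i$.

Let $S_i=U$ for even $i$ and $S_i=V$ for odd $i$, and let $Y_0=U$. Given an infinite subgroup $Y_i\leq S_i$, Proposition \ref{small subgroups} provides a tuple $a_i\in Y_i^{n_i}$ and an $a_i$-definable subgroup $Y_{i+1}\leq S_{i+1}$ with
\[ \delta_{i+1}\leq d(Y_{i+1})\leq2C^2\delta_{i+1}. \]
The group $Y_{i+1}$ is infinite, so the construction continues. The dimensions of the $Y_i$ strictly decrease.

Fix $L\geq1$. We will show that $Y_1,\dots,Y_L$ are all definable over one element of $U^{2n_0}\times W^4$. For large $L$ this contradicts Fact \ref{RN}(2).

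For $i<L$ let $Z_i$ be the union of the $\Aut(M/a_i)$-conjugates of the set
\[ \prod_{i<j\leq L}\bigl(\{a_j\}\times Y_j^{n_j}\bigr). \]
It is $a_i$-definable. We write its elements as $z=(z_{i+1},\dots,z_L)$, where $z_j=(u_j,v_j)$ and $u_j,v_j\in S_j^{n_j}$. Since $Y_j$ is definable over $a_{j-1}$, the components before $z_j$, together with $a_i$, determine a conjugate of $Y_j^{2n_j}$ in which $z_j$ must lie. Applying Lemma \ref{fibres} once for each $j$, we get
\begin{equation} \label{tail}
d(Z_i)\leq C\sum_{j>i}2n_j\cdot2C^2\delta_j=\frac18\sum_{j>i}\delta_{j-1}\leq\frac{\delta_i}4.
\end{equation}

Let $v\in S_j^{n_j}$ and $w\in S_{j+1}^{2n_{j+1}}$. Split $w$ into four blocks $w^1,\dots,w^4$ of length $n_j$, and put
\[ v*w=\Bigl(\sum_{t=1}^{n_j}v(t)\,w^b(t)\Bigr)_{1\leq b\leq4}\in W^4. \]
For $c\in Y_i^{n_i}$ and $z\in Z_i$ define
\[ h_i(c,z)=c*z_{i+1}+\sum_{i<j<L}v_j*z_{j+1}. \]
We claim that there is $c_i\in Y_i^{n_i}$ such that, for all $z,z'\in Z_i$,
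\begin{equation} \label{decode}
h_i(c_i,z)=h_i(c_i,z')\ \Longrightarrow\ z_{i+1}=z'_{i+1}.
\end{equation}
For $1\leq t\leq n_i$, let $R_t$ be the set of those $c$ for which $h_i(c,z)=h_i(c,z')$ for some $z,z'\in Z_i$ such that $z_{i+1}$ and $z'_{i+1}$ differ at the $t$-th place of some block. In that case the product of $c(t)$ with this nonzero difference is determined by $z,z'$ and the other entries of $c$. So $c(t)$ is algebraic over them. Hence every section $D$ of $R_t$ in the $t$-th direction satisfies $D\preceq Z_i^2$. By \eqref{tail}, $d(D)\leq\delta_i/2<d(Y_i)$. Lemma \ref{avoid} gives $c_i$ outside all the $R_t$, which proves the claim.

Let $c_L=0\in Y_L^{n_L}$, and put
\[ h=\sum_{j<L}c_j*(a_{j+1},c_{j+1})\in W^4. \]
Suppose $\gamma\in\Aut(M)$ fixes $a_0$, $c_0$ and $h$. We show by induction that it fixes every $(a_i,c_i)$ with $i\leq L$. Assume this up to some $i<L$, and let $z=((a_j,c_j))_{i<j\leq L}$. Both $z$ and $\gamma z$ lie in $Z_i$. The element
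\[ h_i(c_i,z)=h-\sum_{j<i}c_j*(a_{j+1},c_{j+1}) \]
is fixed by $\gamma$, so it equals $h_i(c_i,\gamma z)$. By \eqref{decode}, $\gamma$ fixes $(a_{i+1},c_{i+1})$.

Therefore $Y_1,\dots,Y_L$ are definable over $(a_0,c_0,h)$, as required.
\end{proof}

\section{Tree properties}

We return to an arbitrary $\aleph_0$-categorical theory $T$.

\begin{Def}
\begin{enumerate}[(1)]
\item $T$ has TP$_2$ if there are a formula $\varphi(x,y)$ and an array $(b_{i,j})_{i,j<\omega}$ such that each row $\{\varphi(x,b_{i,j})\mid j<\omega\}$ is 2-inconsistent, while $\{\varphi(x,b_{i,f(i)})\mid i<\omega\}$ is consistent for every $f:\omega\to\omega$. Otherwise $T$ is NTP$_2$.
\item $T$ has the \emph{strict order property} if some definable preorder has an infinite strict chain. Otherwise $T$ is NSOP.
\end{enumerate}
\end{Def}

Both NTP$_2$ and NSOP pass to interpretable structures, and simple theories have both. The first half of the next proof is the argument for the chain condition in \cite{CKS}.

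\begin{Lemma} \label{chain}
Let $T$ be NTP$_2$ and NSOP, and consider a definable family of subgroups of a definable abelian group. There is no infinite descending chain of finite intersections of members of the family in which each term has infinite index in the previous one.
\end{Lemma}
\begin{proof}
Call $H_1,\dots,H_n$ irredundant if omitting any $H_i$ enlarges the intersection by infinite index. In that case choose $g_{i,j}\in\bigcap_{i'\neq i}H_{i'}$, for $j<\omega$, in distinct cosets of $H_i$. The cosets $g_{i,j}+H_i$ are disjoint for fixed $i$, and $\sum_ig_{i,f(i)}$ lies in every $g_{i,f(i)}+H_i$. By NTP$_2$ and compactness, the size of irredundant families is bounded.

Hence every finite intersection is commensurable with a member of one definable family. On this family, the relation ``$H\cap H'$ has finite index in $H$'' is a preorder, and it is definable by Fact \ref{RN}(1). By NSOP it has no infinite strict chain.
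\end{proof}

\begin{Def} \cite{DW}
A definable bilinear map $U\times V\to W$ is \emph{virtually almost trivial} if $U_0V_0$ is finite for some definable subgroups $U_0\leq U$ and $V_0\leq V$ of finite index.
\end{Def}

Put $U^\flat=\{a\in U\mid aV\text{ is finite}\}$ and $V^\flat=\{x\in V\mid Ux\text{ is finite}\}$. These are definable subgroups. The following is a bilinear form of Neumann's theorem on groups with bounded conjugacy classes; compare \cite{DW}.

\begin{Lemma} \label{neumann}
There is a definable $V_0\leq V$ of finite index such that $U^\flat V_0$ is finite. Consequently, the map is virtually almost trivial if and only if $U^\flat$ has finite index in $U$. The symmetric statements also hold.
\end{Lemma}
\begin{proof}
For the first assertion we may assume $U=U^\flat$. The sizes $|aV|$ have a maximum $k$, and we use induction on $k$. The case $k=1$ is trivial. Let $|aV|=k>1$ and $V'=\Ann(a)$, which has finite index. For every $b\in U$, the image of $bV'$ in $W/aV$ has fewer than $k$ elements. Otherwise $bV'=bV$ has size $k$ and meets $aV$ trivially. Then $(a+b)V$ contains $(a+b)V'=bV$, hence also $aV$, and so has at least $k^2$ elements. Now apply the induction hypothesis to $U\times V'\to W/aV$.

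For the second assertion, note that if $U_0V_0$ is finite and $V_0$ has finite index, then $U_0\leq U^\flat$.
\end{proof}

\begin{Thm} \label{bilinear}
If $T$ is $\aleph_0$-categorical, NTP$_2$ and NSOP, then every definable bilinear map is virtually almost trivial.
\end{Thm}
\begin{proof}
Suppose $U\times V\to W$ is not virtually almost trivial. Using Lemma \ref{chain}, replace $V$ by a finite intersection of annihilators so that this remains true, but the restriction to $U\times\Ann(a)$ is virtually almost trivial whenever $\Ann(a)$ has infinite index in $V$. By Lemma \ref{neumann}, for $a\notin U^\flat$ the group $\Ann(a)$ is then finite modulo $V^\flat$.

By the same lemma, $U/U^\flat$ and $V/V^\flat$ are infinite, and there are definable $U_0,V_0$ of finite index such that $W_0=U^\flat V_0+U_0V^\flat$ is finite. Pass to the induced map
\[ U_0/(U_0\cap U^\flat)\times V_0/(V_0\cap V^\flat)\to W/W_0. \]
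Factoring out a finite subgroup of $W$ enlarges annihilators only by finite index. So we may now assume that $U,V$ are infinite and that $\Ann(a)$ is finite for every nonzero $a\in U$.

Using Lemma \ref{chain} again, replace $U$ by an infinite definable subgroup in which every $\Ann(x)$ is finite or has finite index. For this new map, $\Ann(x)$ is finite whenever $x\notin V^\flat$. By Lemma \ref{neumann}, $aV^\flat$ is finite for some nonzero $a$. So $V^\flat$ is finite, and hence so is $UV^\flat$. The induced map $U\times V/V^\flat\to W/UV^\flat$ is almost nonsingular, contradicting Theorem \ref{main}.
\end{proof}

\begin{Fact} \cite{Macpherson} \label{macpherson}
An $\aleph_0$-categorical NSOP group is nilpotent-by-finite.
\end{Fact}

\begin{proof}[Proof of Corollary \ref{intro cor}]
(1) It suffices to find a definable subgroup of finite index with finite derived subgroup, since we can then take its normal core. By Fact \ref{macpherson}, the Fitting subgroup of our group $G$ is nilpotent of finite index. It is characteristic, hence definable. So we may assume that $G$ is nilpotent and use induction on its class.

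Let $Z=Z(G)$. By induction there is a definable $H\geq Z$ of finite index such that $H'Z/Z$ is finite. For $x,y\in H$, the elements of $H$ that commute with $x$ and $y$ modulo $Z$ form a subgroup of finite index, and they centralize $[x,y]$. Finitely many commutators generate $H'$ modulo $Z$, so $N=C_H(H')$ has finite index. As $N'\leq Z(N)$, the commutator induces a definable bilinear map $N/N'\times N/N'\to N'$. Take $U_0,V_0$ for this map from Theorem \ref{bilinear}. The preimage of $U_0\cap V_0$ in $N$ has finite index and finite derived subgroup.

(2) Apply Theorem \ref{bilinear} to the multiplication of the ring $R$. We get an additive subgroup $R_0$ of finite index with $R_0^2$ finite. The set $I=\{a\in R\mid aR\text{ and }Ra\text{ are finite}\}$ is a definable ideal containing $R_0$. The group $I^2$ lies in the sum of $R_0^2$ and the groups $aR$ and $Ra$, where $a$ runs over representatives of $I/R_0$. So it is finite.
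\end{proof}

\begin{Cor}
\begin{enumerate}
\item An $\aleph_0$-categorical NSOP$_1$ group which is not finite-by-abelian-by-finite has TP$_2$.
\item An $\aleph_0$-categorical stable group is abelian-by-finite, and an $\aleph_0$-categorical stable ring has a null ideal of finite index.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) This follows from Corollary \ref{intro cor}(1), since NSOP$_1$ implies NSOP.

(2) Let $H$ be a definable subgroup of finite index with $H'$ finite. The centralizer in $H$ of each element of $H$ has finite index. By the Baldwin--Saxl chain condition for stable groups, $Z(H)$ is the intersection of finitely many of these centralizers, so it has finite index. For a ring, the same argument applies to the two-sided annihilator of $I$ in $I$.
\end{proof}

\end{document}
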